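# Cone, contraction and flip theorems for log canonical foliations in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the cone, contraction and base-point-free theorems and the existence of flips for log canonical foliations of any rank on complex projective klt varieties of any dimension. The leaves need not be algebraic. We also prove that klt adjoint foliated structures of general type have good minimal models and canonical models, as conjectured by Cascini, Han, Liu, Meng, Spicer, Svaldi and Xie. The main tool is a bound for the Zariski negative part of an adjoint divisor twisted by the poles of a differential form.

## 1. Introduction

All varieties are normal and projective over $\mathbb C$, and $n$ denotes the dimension. A variety $X$ is *potentially klt* if $(X,\Delta)$ is klt for some $\Delta\ge0$.

Following [C+24, C+25], an *adjoint foliated structure* $\mathfrak A=(X,\mathcal F,B,t)$ consists of a foliation $\mathcal F$ on $X$, an $\mathbb R$-divisor $B\ge0$ and a number $t\in[0,1]$ such that
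$$K_{\mathfrak A}=tK_{\mathcal F}+(1-t)K_X+B$$
is $\mathbb R$-Cartier. For a resolution $\pi:W\to X$, write $\pi^*K_{\mathfrak A}=tK_{\mathcal F_W}+(1-t)K_W+B_W$. For a prime divisor $E\subset W$, put $\iota(E)=1$ if $E$ is $\mathcal F_W$-invariant and $\iota(E)=0$ otherwise. The *log discrepancy* of $E$ is
$$a_{\mathfrak A}(E)=1-t\,\iota(E)-\operatorname{coeff}_EB_W .$$
The structure is *lc* if $\inf_E a_{\mathfrak A}(E)\ge0$, and *klt* if $\inf_E a_{\mathfrak A}(E)>0$. For $t=1$, lc means that the foliated pair $(\mathcal F,B)$ is log canonical in the usual sense.

### Results

**Theorem A.** *Let $\mathfrak A$ be an lc structure on a potentially klt variety $X$, and put $K=K_{\mathfrak A}$. For example, $K=K_{\mathcal F}+B$ for any lc foliated pair on $X$.*

1. *If $A$ is an ample $\mathbb R$-divisor and $K+A$ is nef, then $K+A$ is semiample.*
2. *We have $\overline{NE}(X)=\overline{NE}(X)_{K\ge0}+\sum R_j$, where the $R_j$ are the $K$-negative extremal rays. Each $R_j$ is spanned by a rational curve $C_j$ with $0<-K\cdot C_j\le 2n$. For ample $A$, only finitely many $R_j$ are $(K+A)$-negative.*
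3. *Each $R_j$ has a contraction $X\to Z$ to a projective variety, and there is a klt pair $(X,\Delta)$ with $K_X+\Delta\sim_{\mathbb R,Z}\frac12K$. If the contraction is birational, then $K$ has an ample model $X^+$ over $Z$. The variety $X^+$ is potentially klt and the induced structure is lc. In particular, flips exist.*
4. *Suppose $X$ is $\mathbb Q$-factorial. For ample $A$, there is a $(K+A)$-MMP ending with a good minimal model or a Mori fibre space. If $K$ is not pseudo-effective and $H$ is ample with $K+H$ nef, there is a $K$-MMP with scaling of $H$ ending with a Mori fibre space.*
5. *If $-K$ is ample, then $X$ is of Fano type.*

**Theorem B.** *Let $\mathfrak A=(X,\mathcal F,B,t)$ be klt with $t<1$. Then $X$ is potentially klt. If $K_{\mathfrak A}$ is big, or if $K_{\mathfrak A}$ is pseudo-effective and $B$ is big, then $\mathfrak A$ has a good minimal model. That is, there is a $K_{\mathfrak A}$-negative birational contraction $\phi$ with $\phi_*K_{\mathfrak A}$ semiample.*

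*In particular, if $K_{\mathfrak A}$ is big then $\mathfrak A$ has a canonical model. If it is also a $\mathbb Q$-divisor, then $\bigoplus_{m\ge0} H^0(X,\lfloor mK_{\mathfrak A}\rfloor)$ is finitely generated.*

**Theorem C.** *Let $\mathcal F$ be an lc foliation on a $\mathbb Q$-factorial $e_0$-lc variety $X$, where $e_0>0$, and put $K_t=tK_{\mathcal F}+(1-t)K_X$. Suppose that $t_0=\min\{t\in[0,1]: K_t\text{ is pseudo-effective}\}$ exists and lies in $(0,1)$. Then:*

1. *There are a birational contraction $X\dashrightarrow X'$ and a Mori fibre space $X'\to Z$ such that $K_{t_0}$ is numerically trivial over $Z$.*
2. *The number $t_0$ is rational. Its numerator is bounded in terms of $n$ and a positive lower bound for $(1-t_0)e_0$.*
3. *For ample $H$, the threshold $\tau(t)=\min\{s\ge0:K_t+sH\text{ is pseudo-effective}\}$ is affine on some interval $[t_0-\varepsilon,t_0]$.*

### Previous results

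The foliated MMP was known in the following settings.

- **Surfaces:** McQuillan and Brunella [McQ08, Bru15].
- **Threefolds:** Spicer, Cascini–Spicer and Chaudhuri–Mascharak [Spi20, CS21, CS20, CM24].
- **Rank one:** the cone theorem holds in all dimensions [BM16, CS23], and McQuillan developed an MMP using Deligne–Mumford stacks [McQ].
- **Smooth foliations of corank one:** see the recent preprint [Sm26].
- **Algebraically integrable foliations:** all dimensions [ACSS21, CHLX23, LMX25, C+24, C+25].

Results of the type of Theorem B were known for algebraically integrable foliations [C+24, C+25], on surfaces [SS23, Su26], and in corank one on threefolds [Th26].

Theorems A and B have no restriction on the dimension, the rank or the leaves. Theorem B proves [C+25, Conjecture 2.1(2)] and the general type case of Conjecture 2.1(1) there. Theorem A(5) confirms the expectation stated after [C+25, Theorem C]. Theorem A(2) answers the first half of the bend-and-break question in [CS26, §1] for lc foliations on klt varieties.

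We do not prove that the $K_{\mathcal F}$-MMP terminates when $K_{\mathcal F}$ is pseudo-effective and no ample divisor is added. Nor do we claim that the curves $C_j$ are tangent to $\mathcal F$. The ample divisor in Theorem A(1) is necessary [McQ08, CMS26].

### Method

Hashizume [Has18] studies $K_X+\Delta$ through the plane of divisors $K_X+t\Delta+sH$. He lowers $t$ below $1$ and compensates with an ample divisor, so that [BCHM] applies. He then follows the pseudo-effective threshold $s=\tau(t)$, whose linearity produces fibrations.

A similar plane of divisors appears here for $K_{\mathcal F}=K_X+N$, where $N$ is the determinant of the normal sheaf. Theorem C is the direct analogue of his linearity statement. The difficulty is that $N$ is not a boundary. The next theorem shows that it behaves like one.

Let $\omega\neq0$ be a rational $q$-form on $X$, and let $\operatorname{div}_X\omega$ be its divisor of zeros and poles in codimension one. For a prime divisor $E$ on a smooth model $W$, let $\operatorname{ord}^{\log}_E\omega$ be the order of $\omega$ as a rational section of $\Omega^q_W(\log E)$ at the generic point of $E$. For an $\mathbb R$-Cartier divisor $N$ on $X$, let $\operatorname{ord}_EN$ be the coefficient of $E$ in its pullback, and put
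$$\ell_E(\omega,N)=\operatorname{ord}^{\log}_E\omega+\operatorname{ord}_EN .$$
We write $\sigma_E$ for Nakayama's asymptotic order of vanishing.

**Theorem D.** *Let $(X,\Delta)$ be a klt pair with $K_X+\Delta$ pseudo-effective. Let $N$ be $\mathbb R$-Cartier with $\operatorname{div}_X\omega+N\ge0$. Then $K_X+\Delta+N$ is pseudo-effective, and for every prime divisor $E$ over $X$,*
$$\sigma_E(K_X+\Delta+N)\le\sigma_E(K_X+\Delta)+\ell_E(\omega,N).$$

The pseudo-effectivity is essentially due to Campana and Păun [CP19]. The inequality is the new point, and we prove it in Sections 3 and 4. In Section 5, iterating it turns each step of the foliated MMP into a step of an ordinary klt MMP. No resolution of foliation singularities is needed.

## 2. Preliminaries

**Asymptotic orders.** For big $D$, we have $\sigma_E(D)=\inf\{\operatorname{ord}_ED':0\le D'\sim_{\mathbb R}D\}$. For pseudo-effective $D$, we have $\sigma_E(D)=\lim_{s\downarrow0}\sigma_E(D+sH)$ with $H$ ample. The function $\sigma_E$ is numerical, homogeneous, subadditive and lower semicontinuous, and it vanishes on nef divisors. If $\pi$ is a birational morphism and $G\ge0$ is $\mathbb R$-Cartier and $\pi$-exceptional, then
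$$\sigma_E(\pi^*D+G)=\sigma_E(D)+\operatorname{ord}_EG.\tag{2.1}$$
See [Nak04, Ch. III].

**Uniformly klt structures.** Write $a_{X,\Theta}(E)$ for the usual log discrepancy, and $a_X=a_{X,0}$. Let $(X,\Delta)$ be klt, let $D$ be $\mathbb R$-Cartier on $X$, and let $W$ be smooth and birational to $X$. There is $C>0$ such that, for all $E$,
$$C^{-1}a_W(E)\le a_{X,\Delta}(E)\le Ca_W(E),\qquad|\operatorname{ord}_ED|\le Ca_W(E).\tag{2.2}$$
Indeed, on a common log resolution $V$, any reduced simple normal crossing (snc) divisor $\Sigma$ satisfies $0\le\operatorname{ord}_E\Sigma\le a_V(E)$.

Call $\mathfrak A$ *uniformly klt* if $a_{\mathfrak A}\ge\delta a_W$ for some $\delta>0$. By (2.2), this does not depend on $W$.

A *general representative* of a semiample $\mathbb R$-divisor is an $\mathbb R$-linearly equivalent combination, with sufficiently small positive coefficients, of general members of free linear systems. By Bertini's theorem, its order along every $E$ is at most $\delta' a_W(E)$, with $\delta'$ as small as we wish. So adding it to the boundary preserves the uniformly klt property.

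**Foliations and forms.** Let $\mathcal F$ have corank $q$. Fix a rational $q$-form $\omega$ that generically spans the determinant of the conormal sheaf. On each model $W$ put $N_W=-\operatorname{div}_W\omega$. Then we may take $K_{\mathcal F_W}=K_W+N_W$.

Let $E=\{z=0\}\subset W$, and rescale $\omega$ locally to have order zero along $E$. It vanishes along $E$ as a logarithmic form exactly when $dz\wedge\omega$ vanishes along $E$, that is, when $E$ is invariant. In that case it vanishes to order one. Hence
$$\ell_E(\omega,N_W)=\iota(E)\qquad\text{for }E\subset W.\tag{2.3}$$
When $X$ is $\mathbb Q$-factorial, we write $N=N_X$ and $\ell_E=\ell_E(\omega,N)$. Then (2.3) gives
$$K_{\mathfrak A}=K_X+B+tN,\qquad a_{\mathfrak A}(E)=a_X(E)-\operatorname{ord}_EB-t\ell_E.\tag{2.4}$$

**The classical MMP.** We use the cone, contraction and base-point-free theorems for klt pairs, with Kawamata's length bound $2n$. From [BCHM] we use small $\mathbb Q$-factorializations, and minimal and canonical models of klt pairs of (relative) general type. We also use the following.

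- [BCHM, Cor. 1.4.2 and 3.9.2]. Let $(X,\Delta+H)$ be $\mathbb Q$-factorial klt, with $\Delta,H\ge0$, $\Delta$ big and $K_X+\Delta+H$ nef. Then the $(K_X+\Delta)$-MMP with scaling of $H$ ends with a good minimal model or a Mori fibre space.
- [Bir21, Thm. 1.1]. For $e>0$, the $e$-lc Fano varieties of a given dimension form a bounded family.
- A special case of [Bir21, Thm. 1.8]. Fix a $\mathbb Q$-factorial variety $X$, a numerical class on it, and $e>0$. There is $\kappa>0$ such that $(X,(1+\kappa)\Delta)$ is lc whenever $(X,\Delta)$ is $e$-lc and $\Delta$ lies in that class.

**Lemma 2.1.** *Let $Y$ be smooth, $\Theta$ an $\mathbb R$-divisor and $D$ a big $\mathbb R$-divisor. Let $0\le e<1$ and $\delta>0$. Suppose that*
$$a_{Y,\Theta}(E)-\sigma_E(D)\ge e+\delta a_Y(E)\quad\text{for all }E\text{ over }Y.$$
*Then there is $0\le D'\sim_{\mathbb R}D$ with $a_{Y,\Theta+D'}(E)>e$ for all $E$.*

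*Proof.* Write $D\sim_{\mathbb R}H+\Gamma$ with $H$ ample and $\Gamma\ge0$. By (2.2), choose $s\in(0,1)$ with $\operatorname{ord}_E(s\Gamma)\le\frac\delta2a_Y(E)$ for all $E$. Let $D_0$ be a close rational approximation of $(1-s)D+\frac s2H$. Then $D_0$ is big, $\sigma_E(D_0)\le\sigma_E(D)$ for all $E$, and $D\sim_{\mathbb R}D_0+H_0+s\Gamma$ with $H_0$ ample.

Let $G=K_Y+(n+1)H_1$ with $H_1$ very ample. Take a large divisible $m$ such that $1/m<1-e$ and $H_0-G/m$ is ample. Put $\mathcal J=\mathcal J(\|mD_0\|)$. By [Laz04, §11.2], the sheaf $\mathcal O(mD_0+G)\otimes\mathcal J$ is globally generated, and $\mathcal J^k$ contains the base ideal of $|kmD_0|$ for all $k$. So the base ideal $\mathfrak b$ of $|mD_0+G|$ satisfies $\operatorname{ord}_E\mathfrak b\le m\sigma_E(D_0)$ for all $E$.

Let $D'$ be the sum of $s\Gamma$, of $1/m$ times a general member of $|mD_0+G|$, and of a general representative of $H_0-G/m$. On a log resolution of $\mathfrak b$, $\Theta$ and $\Gamma$, the crepant pullback of $\Theta+D'$ has snc support and all its coefficients are less than $1-e$. The lemma follows. ∎

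## 3. A mean value inequality

Let $(W,g)$ be a compact connected Kähler manifold of dimension $n$, with $g$ viewed as a $(1,1)$-form. Put
$$\mu=\frac{g^n}{\int g^n},\qquad\operatorname{tr}\alpha=\frac{\alpha\wedge g^{n-1}}{g^n},\qquad\Box v=\operatorname{tr}(dd^cv).$$
Thus $\operatorname{tr}g=1$. Let $\mathcal H$ be the set of smooth $\psi$ with $g+dd^c\psi>0$, and let $\|\cdot\|$ be the norm of $L^{2n}(\mu)$.

The next proof compares with an auxiliary Monge–Ampère equation, an idea taken from Guo, Phong, Song and Sturm [GPS24, GPSS24].

**Lemma 3.1.** *For each $b>0$ there is $C=C(n,b)$ with the following property. Suppose that for every $\psi\in\mathcal H$ there is $c\in\mathbb R$ with $\|\psi-c\|\le b$. Let $u\ge0$ and $\nu>0$ be smooth functions with*
$$\Box u\ge-1-\nu,\qquad\int u\,d\mu\le b.$$
*Then $\mu\{u>C\}\le\int\nu\,d\mu$.*

*Proof.* Put $\Lambda=\sup\{\|\psi\|:\psi\in\mathcal H,\ \max\psi=0\}$. It is finite, since sup-normalized $g$-plurisubharmonic (psh) functions are bounded in every $L^p$ with $p<\infty$.

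*Step 1.* We claim that if $v$ is smooth, $\Box v\ge-1$ and $\mu\{v\ge s\}\le x$ with $0<x\le2^{-n-1}$, then
$$\max v\le s+c_n\Lambda x^{1/(2n)},\tag{3.1}$$
where $c_n$ depends only on $n$.

Choose a smooth $f>0$ with $\int f\,d\mu=1$ and $f\ge1/(2x)$ on $\{v\ge s\}$. By Yau's theorem [Yau78], there is $\psi\in\mathcal H$ with $(g+dd^c\psi)^n=fg^n$ and $\max\psi=0$. Put $\delta=2(2x)^{1/n}\le1$. On $\{v\ge s\}$, the arithmetic–geometric mean inequality gives
$$\Box\psi\ge f^{1/n}-1\ge1/\delta.$$
So $v+\delta\psi$ is subharmonic on the proper open subset $\{v>s\}$, and it is at most $s$ on the boundary. Hence $v-s\le-\delta\psi$ everywhere. For $r=2\Lambda(8x)^{1/(2n)}$, Chebyshev's inequality gives
$$\mu\{v\ge s+r\}\le(\delta\Lambda/r)^{2n}=x/2.$$
Repeat this with $(s+r,x/2)$ in place of $(s,x)$. The increments form a geometric series, which proves (3.1).

*Step 2.* Fix $x=x(n)\le2^{-n-1}$ with $c_nx^{1/(2n)}\le1/2$, and put $b'=bx^{-1/(2n)}$. Let $\psi\in\mathcal H$ have maximum $0$, and let $\|\psi-c\|\le b$. Then $c\le b$. Also $\mu\{\psi\ge c+b'\}\le x$, so (3.1) gives $0\le c+b'+\Lambda/2$. Therefore $\|\psi\|\le2b'+\Lambda/2$, and so $\Lambda\le4b'$.

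Now let $v\le u$ be smooth with $\Box v\ge-2$. Since $\mu\{v\ge b/x\}\le x$, applying (3.1) to $v/2$ gives $v\le C$ for some $C=C(n,b)$.

*Step 3.* Suppose that $\mu\{u>C\}>\int\nu\,d\mu$. Choose a smooth $0\le\xi\le1$, supported in $\{u>C\}$, with $\int\xi\,d\mu=\int\nu\,d\mu$. Solve $\Box w=\xi-\nu$ with $\min w=0$. At a minimum point $y$ of $w$ we have $\xi(y)\ge\nu(y)>0$, so $u(y)>C$. The function $v=u-w$ satisfies $v\le u$, $\Box v\ge-2$ and $v(y)>C$. This contradicts Step 2. ∎

## 4. Proof of Theorem D

In this section we often omit pullbacks from the notation.

### 4.1. Fujita approximation

The next lemma is a form of the special Fujita approximation conjectured by Chi Li [Li21] and proved by Trusiani [Tru26]. The estimate for $F$ alone is the orthogonality theorem of [BDPP13]. We include a short proof.

**Lemma 4.1.** *Let $R$ be a big $\mathbb Q$-divisor on a smooth variety $Y$, and let $\eta>0$. There are a birational morphism $\rho:W\to Y$ with $W$ smooth and a decomposition $\rho^*R=Q+F$ into $\mathbb Q$-divisors, with $Q$ ample and $F\ge0$, such that*
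$$Q^n>\operatorname{vol}(R)-\eta,\qquad Q^{n-1}\cdot(F+K_{W/Y})<\eta.$$
*We may take $\rho$ to be a log resolution of any given divisor.*

*Proof.* Siu's inequality says that $\operatorname{vol}(M-M')\ge M^n-nM^{n-1}\cdot M'$ for nef $M,M'$ [Laz04, §2.2]. Let $A,M_1,M_2$ be nef on a model over $Y$. Suppose that $H_0-A$ and $H_0-M_i$ are pseudo-effective, where $H_0$ is a fixed ample divisor on $Y$. Expanding Siu's inequality gives
$$\operatorname{vol}(A+s(M_1-M_2))\ge A^n+nsA^{n-1}\cdot(M_1-M_2)-Cs^2\qquad(|s|\le1),\tag{4.1}$$
with $C$ depending only on $n$ and $H_0^n$.

Put $v(s)=\operatorname{vol}(R+sK_Y)$. Since $v^{1/n}$ is concave near $0$, the function $v$ has a finite left derivative at $0$. For small rational $s>0$, Fujita's theorem [Laz04, §11.4] gives a smooth model $V\to Y$ on which $R-sK_Y=A+F_0$, with $A$ an ample $\mathbb Q$-divisor, $F_0\ge0$ and $A^n\ge v(-s)-s^2$.

Write $K_Y=M_1-M_2$ with $M_i$ ample on $Y$, and add the inequalities (4.1) for $s$ and $-s$. Since $\operatorname{vol}(A-sK_Y)\le v(-2s)$, we get
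$$\operatorname{vol}(A+sK_Y)\ge2v(-s)-v(-2s)-O(s^2)=v(0)-o(s).\tag{4.2}$$

In particular $D=A+sK_V$ is big. By [BCHM], applied to $K_V+A/s$, it has a minimal model $V\dashrightarrow V'$. Let $W$ be a sufficiently high common resolution, and let $Q$ be the pullback to $W$ of the transform of $D$ on $V'$. Then $Q$ is nef, $Q^n=\operatorname{vol}(D)$, and $D-Q$ is effective and exceptional over $V'$.

The divisor $F=R-Q=F_0-sK_{V/Y}+(D-Q)$ has effective pushforward to $Y$, and $-F$ is nef over $Y$. So $F\ge0$ by the negativity lemma. Hence
$$\operatorname{vol}(A+sK_Y)\le Q^n\le v(0).$$
The Khovanskii–Teissier inequality, combined with Fujita's theorem, gives
$$Q^{n-1}\cdot(A+sK_Y)\ge(Q^n)^{(n-1)/n}\operatorname{vol}(A+sK_Y)^{1/n}\ge\operatorname{vol}(A+sK_Y).$$
Both $K_{W/V}$ and $D-Q$ are exceptional over $V'$, so they have zero intersection with $Q^{n-1}$. By (4.2),
$$s\,Q^{n-1}\cdot K_{W/Y}=Q^n-Q^{n-1}\cdot(A+sK_Y)\le o(s).$$

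Next write $F=(R+H_1)-(Q+H_1)$, where $H_1$ and $R+H_1$ are ample on $Y$. Then (4.1) and $\operatorname{vol}(Q+sF)\le v(0)$ give $s\,Q^{n-1}\cdot F\le o(s)$.

So both required inequalities hold for small $s$. By Kodaira's lemma, we can move a small effective divisor from $Q$ to $F$ to make $Q$ ample. ∎

### 4.2. The main estimate

**Proposition 4.2.** *Let $Y$ be smooth and $(Y,\Delta)$ klt, with $\Delta$ rational and $K_Y+\Delta\sim_{\mathbb Q}\Gamma\ge0$. Let $\omega\ne0$ be a rational $q$-form and put $N=-\operatorname{div}_Y\omega$. Let $E\subset Y$ be a component of multiplicity one of the zero divisor of a morphism $z_1:Y\to\mathbb P^1$. Then for every ample $\mathbb Q$-divisor $H$, the divisor $R=\Gamma+N+H$ is big and*
$$\sigma_E(R)\le\operatorname{ord}_E\Gamma+\ell_E(\omega,N).$$

The use of Bochner's formula with smoothed Monge–Ampère equations follows Enoki and Guenancia (see [Gue16]). Here we choose the Kähler class to approximate the positive part of $R$ itself.

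*Proof.* We first assume that $R$ is big. Step 3 removes this assumption.

Normalize $dd^c$ by $dd^c\log|z|^2=[z=0]$. For a $\mathbb Q$-divisor $D$ with a smooth metric, write $\lambda_D=\log|s_D|^2$, so that $dd^c\lambda_D=[D]-\theta_D$ with $\theta_D$ the curvature form. Fix metrics for the divisors on $Y$, with $\theta_H$ Kähler, and put $\theta=\theta_\Gamma+\theta_N+\theta_H$. The form $\omega$ defines a holomorphic section $\hat\omega$ of $\Omega^q_Y\otimes\mathcal O(N)$.

Choose a smooth volume form $dV_Y$ with Ricci form $\theta_\Delta-\theta_\Gamma$, scaled so that
$$\mu_0=e^{\lambda_\Gamma-\lambda_\Delta}dV_Y$$
is a probability measure. Since $(Y,\Delta)$ is klt, its density is in $L^p$ for some $p>1$. Let $\mathcal P$ be the set of $\theta$-psh functions on $Y$ with supremum $0$. By Hölder's inequality, $\mathcal P$ is bounded in $L^{2n}(\mu_0)$.

Take $0<\eta<\operatorname{vol}(R)/2$, and take $W,Q,F$ from Lemma 4.1 with $\rho$ a log resolution of $\Delta+\Gamma$. Below, $C$ denotes constants independent of $\eta$, of $W$, and of the parameters $\varepsilon$ and $r$. Constants $C_W$ may depend on $W,Q,F$ but not on $\varepsilon$. We have $Q^n\ge1/C$. Since $R-Q$ is effective, intersection numbers of $Q$ with fixed nef divisors from $Y$ are at most $C$.

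*Step 1: the metrics.* Let $D_i$ be the components of $\rho^*(\Delta+\Gamma)+K_{W/Y}+F$, with defining sections $s_i$ satisfying $|s_i|\le1$. Write
$$\rho^*\Gamma=\sum c_iD_i,\qquad K_{W/Y}=\sum k_iD_i,\qquad F=\sum f_iD_i,$$
$$\rho^*(\Delta-\Gamma)-K_{W/Y}=\sum d_iD_i.$$
The last divisor has snc support, and $-(c_i+k_i)\le d_i<1$. On $W$ we have $\mu_0=\prod|s_i|^{-2d_i}dV_W$, where $dV_W$ is a smooth volume form with Ricci form $\sum d_i\theta_{D_i}$.

For $0<\varepsilon<1$, let $\mu_\varepsilon$ be the probability measure proportional to $\prod(|s_i|^2+\varepsilon)^{-d_i}dV_W$. As $\varepsilon\to0$, its density converges to that of $\mu_0$ in $L^p(dV_W)$, for some $p>1$ depending on $W$.

Fix a Kähler form $\beta\in c_1(Q)$. Yau's theorem gives a Kähler form
$$g=\beta+dd^c\varphi_\varepsilon,\qquad g^n=(Q^n)\,\mu_\varepsilon.$$
We use the notation of Section 3 for this $g$. We have
$$\operatorname{Ric}g=\sum d_i\vartheta_i,\qquad\text{where }\ \vartheta_i=\theta_{D_i}+dd^c\log(|s_i|^2+\varepsilon)\ge\frac{\varepsilon}{|s_i|^2+\varepsilon}\,\theta_{D_i}.$$
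Put $\chi=\varepsilon+\sum_i\varepsilon/(|s_i|^2+\varepsilon)$. For a suitable constant, the forms $\Xi_i=\vartheta_i+C_W\chi\beta$ are semipositive. With a larger constant,
$$\operatorname{Ric}g\ge-\sum(c_i+k_i)\Xi_i-C_W\chi\beta.\tag{4.3}$$

We claim that
$$\int_W\chi\,\beta\wedge g^{n-1}\to0\quad\text{as }\varepsilon\to0.\tag{4.4}$$
The densities of the $\mu_\varepsilon$ are bounded in $L^p$, so Kołodziej's theorem [Koł98] gives $\operatorname{osc}\varphi_\varepsilon\le C_W$. Put $\lambda=\sum\log|s_i|^2$. The Chern–Levine–Nirenberg inequality [Dem, Ch. III, §3] then gives $\int(-\lambda)\,\beta\wedge g^{n-1}\le C_W$. So the set $\{\lambda<-T\}$ has mass at most $C_W/T$. The function $\chi$ is uniformly bounded, and it tends to $0$ uniformly on $\{\lambda\ge-T\}$. This proves (4.4).

*Step 2: a differential inequality.* Define $\gamma$ on $W$ by
$$\theta+dd^c\gamma=g+[F],\qquad\sup\gamma=0.$$
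Then $\gamma-\lambda_F$ is smooth. Every $\theta$-psh function on $W$ descends to $Y$, so $\gamma\in\mathcal P$. Put
$$u=\log|\hat\omega|_g^2+\lambda_\Gamma-\gamma,\qquad u_\varepsilon=u+\sum(c_i-f_i)\log\bigl(1+\varepsilon/|s_i|^2\bigr).$$
By dominated convergence, $\int|u_\varepsilon-u|\,d\mu_\varepsilon\to0$. Moreover $u_\varepsilon=\log|\hat\omega|_g^2+w$, where $w$ is smooth and
$$dd^cw=\theta_N+\theta_H-g+\sum(c_i-f_i)\vartheta_i.\tag{4.5}$$

The eigenvalues of the mean curvature of $\Omega^q_W$ are the negatives of sums of $q$ Ricci eigenvalues. So if $\operatorname{Ric}g\ge-S$ with $S\ge0$, Bochner's formula gives
$$\Box\log|\hat\omega|^2_g\ge-\operatorname{tr}S-\operatorname{tr}\theta_N$$
away from the zeros of $\hat\omega$. Combine this with (4.3) and (4.5). The terms $c_i\vartheta_i$ cancel, and we obtain
$$\Box u_\varepsilon\ge\operatorname{tr}\theta_H-1-\nu,\qquad\nu=\operatorname{tr}\Bigl(\sum(k_i+f_i)\Xi_i+C_W\chi\beta\Bigr)>0.$$
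By (4.4) and Lemma 4.1,
$$\lim_{\varepsilon\to0}\int\nu\,d\mu_\varepsilon=\frac{Q^{n-1}\cdot(K_{W/Y}+F)}{Q^n}<\frac{\eta}{Q^n}.\tag{4.6}$$

Fix a smooth convex function $m$ with $m(x)=0$ for $x\le-1$ and $m(x)=x$ for $x\ge1$. The function $u_\varepsilon$ tends to $-\infty$ at the zeros of $\hat\omega$. So $m(u_\varepsilon+T)$ is smooth on $W$ for every real $T$, and
$$\Box\, m(u_\varepsilon+T)\ge m'(u_\varepsilon+T)\,(\operatorname{tr}\theta_H-1-\nu).\tag{4.7}$$

*Step 3: bigness.* Integrate (4.7) against $\mu_\varepsilon$. Let $T\to\infty$ and then $\varepsilon\to0$. This gives $H\cdot Q^{n-1}\le Q^n+\eta$. Since $H\cdot Q^{n-1}\ge(H^n)^{1/n}(Q^n)^{(n-1)/n}$, letting $\eta\to0$ gives $\operatorname{vol}(R)\ge H^n$.

Apply this with $sH$ in place of $H$, for rational $s>0$. Whenever $\Gamma+N+sH$ is big, its volume is at least $s^nH^n$. It is big for $s\gg0$. By continuity of the volume, it is therefore big for all $s>0$.

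*Step 4: $u$ is bounded above outside a small set.* The set $\mathcal P$ is bounded in $L^{p'}(dV_W)$ for every $p'<\infty$. By Hölder's inequality and the convergence of the densities, $\mathcal P$ is bounded by $C$ in $L^{2n}(\mu_\varepsilon)$ once $\varepsilon$ is small enough in terms of $W$.

For $\psi\in\mathcal H$ put $c=\sup(\gamma+\psi)$. Then $\psi-c=(\gamma+\psi-c)-\gamma$ is a difference of two elements of $\mathcal P$. Hence $\|\psi-c\|\le C$.

The norm of $\hat\omega$ with respect to $\theta_H$ is bounded on $Y$, and $\theta_H\le n(\operatorname{tr}\theta_H)\,g$. Thus $|\hat\omega|^2_g\le C(\operatorname{tr}\theta_H)^q$. We also have
$$\int\operatorname{tr}\theta_H\,d\mu_\varepsilon=\frac{H\cdot Q^{n-1}}{Q^n}\le C,\qquad\lambda_\Gamma\le C,\qquad\gamma\in\mathcal P.$$
Therefore $\int m(u_\varepsilon)\,d\mu_\varepsilon\le C$ for small $\varepsilon$.

By (4.7), Lemma 3.1 applies to $m(u_\varepsilon)$. Since $u_\varepsilon\le m(u_\varepsilon)$, it gives $\mu_\varepsilon\{u_\varepsilon>C\}\le\int\nu\,d\mu_\varepsilon$. Now use (4.6), the convergence $\mu_\varepsilon\to\mu_0$ in total variation, and $\int|u_\varepsilon-u|\,d\mu_\varepsilon\to0$. For each $\eta$ we can fix $\varepsilon$ so that
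$$\mu_0\{u>C\}\le C\eta.\tag{4.8}$$

*Step 5: growth along $E$.* Complete $z_1$ to coordinates $z_1,\dots,z_n$ near a small closed polydisc $U\subset Y$ centred at a general point of $E$. We may assume that no other component of $\Gamma$ or $N$ meets $U$. We may also assume that $\omega=z_1^k\omega'$ on $U$, where $k=\operatorname{ord}_E^{\log}\omega$ and $\omega'$ is a nowhere vanishing section of $\Omega^q_Y(\log E)$. These choices do not depend on $\eta$. Below we discard the measure zero set over which $\rho$ is not an isomorphism.

Put $\sigma=\sigma_E(R)$ and $\alpha=\sigma-\operatorname{ord}_E\Gamma-\ell_E(\omega,N)$. We must show that $\alpha\le0$.

Since $Q$ is ample, $\operatorname{ord}_EF\ge\sigma$. So $\gamma-\sigma\lambda_E$ is $(\theta-\sigma\theta_E)$-psh on $Y$. Its $L^1(dV_Y)$ norm is at most $C$, so it is bounded above by $C$. Thus $\gamma\le\sigma\log|z_1|^2+C$ on $U$.

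On $U\setminus E$ define
$$h=\frac{i\,dz_1\wedge d\bar z_1}{|z_1|^2}+\sum_{j\ge2}i\,dz_j\wedge d\bar z_j,\qquad\Phi=\frac{n\,g\wedge h^{n-1}}{h^n}.$$
Then $g\le\Phi h$, so $|\omega'|_g^2\ge\Phi^{-q}|\omega'|_h^2\ge\Phi^{-q}/C$. Hence
$$u\ge-q\log\Phi-\alpha\log|z_1|^2-C.\tag{4.9}$$

For small $r>0$ let $U_r=U\cap\{r/2<|z_1|<r\}$. The volume $v_0=\int_{U_r}h^n$ does not depend on $r$. Choose a smooth semipositive $(1,1)$-form $\zeta_r$ on $\mathbb P^1$, with total mass independent of $r$, that dominates $i\,dz\wedge d\bar z/|z|^2$ on $\{r/2<|z|<r\}$. Then
$$\int_{U_r}\Phi\,h^n\le C\int_Wg\wedge\bigl(\theta_H^{n-1}+z_1^*\zeta_r\wedge\theta_H^{n-2}\bigr)\le C,$$
because the middle integral is an intersection number. (For $n=1$, omit the second term.)

So $\Phi\le2C/v_0$ on a subset of $U_r$ of $h^n$-measure at least $v_0/2$. This subset has $\mu_0$-measure at least $c(r)$, where $c(r)>0$ does not depend on $\eta$.

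Given $r$, choose $\eta$ so small that the right side of (4.8) is less than $c(r)$. Then some point of $U_r$ satisfies both $u\le C$ and $\Phi\le C$. By (4.9), we have $-\alpha\log|z_1|^2\le C$ at that point. Since $C$ does not depend on $r$, letting $r\to0$ gives $\alpha\le0$. ∎

*Proof of Theorem D.* Take a rational function $z_1$ of order one along $E$. Let $\pi:Y\to X$ be a log resolution on which $E$ is a divisor and $z_1$ is a morphism. Write $K_Y+\Delta_Y=\pi^*(K_X+\Delta)+G_1$, with $(Y,\Delta_Y)$ klt and $G_1\ge0$ exceptional. Choose an exceptional $G_2\ge0$ with $\operatorname{div}_Y\omega+\pi^*N+G_2\ge0$.

By (2.1), replacing $(X,\Delta,N)$ by $(Y,\Delta_Y,\pi^*N+G_2)$ adds $\operatorname{ord}_E(G_1+G_2)$ to both sides of the inequality. It does not affect pseudo-effectivity. So we may assume $X=Y$. By subadditivity of $\sigma_E$, we may also assume $N=-\operatorname{div}_Y\omega$.

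Choose a klt $\mathbb Q$-boundary $\Delta'$ such that $\Delta'-\Delta$ is ample with arbitrarily small class. Then $K_Y+\Delta'$ is big. Given $\delta>0$, choose $0\le\Gamma\sim_{\mathbb Q}K_Y+\Delta'$ with $\operatorname{ord}_E\Gamma\le\sigma_E(K_Y+\Delta)+\delta$. Apply Proposition 4.2, and let $H$, $\Delta'-\Delta$ and $\delta$ tend to zero. The theorem follows from the lower semicontinuity of $\sigma_E$. ∎

Taking $K_X+\Delta$ ample in Theorem D shows that, in the notation of (2.4),
$$\ell_E\ge0\quad\text{if }X\text{ is }\mathbb Q\text{-factorial klt}.\tag{4.10}$$

## 5. Reduction to klt pairs

**Theorem 5.1.** *Let $X$ be $\mathbb Q$-factorial klt. Let $\mathfrak A=(X,\mathcal F,B,t)$ be uniformly klt, with $t<1$, $B$ big and $L=K_{\mathfrak A}$ nef. For every $\varepsilon\in(0,1)$ there is a klt pair $(X,\Delta)$ with*
$$\Delta\ge(1-\varepsilon)B,\qquad L\sim_{\mathbb R}(1-t)(K_X+\Delta).$$

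*Proof.* Call an $\mathbb R$-divisor $P$ *admissible* if $P+N$ is pseudo-effective and $\sigma_E(P+N)\le\ell_E$ for all $E$. This is a closed condition on the class of $P$. We need two facts.

(i) If $P$ is nef and $P\sim_{\mathbb R}K_X+\Delta$ with $(X,\Delta)$ klt, then $P$ is admissible. This is Theorem D.

(ii) If $P$ is admissible, then $L+tP\sim_{\mathbb R}K_X+\Delta$ for a klt pair with $\Delta\ge(1-\varepsilon)B$.

To prove (ii), note that $L+tP=K_X+(1-\varepsilon)B+D$, where $D=\varepsilon B+t(P+N)$ is big. By (2.4) and (2.2), there is $\delta>0$ with
$$a_{X,(1-\varepsilon)B}(E)-\sigma_E(D)\ge a_{\mathfrak A}(E)\ge\delta a_X(E)\quad\text{for all }E.$$
Apply Lemma 2.1 to $\pi^*D$ on a resolution $\pi:Y\to X$, with $e=0$ and $\Theta=(1-\varepsilon)\pi^*B-K_{Y/X}$. Then $\Delta=(1-\varepsilon)B+\pi_*D'$ is as required.

Now choose an ample $H$ such that $L/(1-t)+H-K_X$ is ample. Define nef divisors
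$$P_k=\frac L{1-t}+t^kH,\qquad\text{so that}\qquad P_{k+1}=L+tP_k.$$
By (i), $P_0$ is admissible. By (ii), (i) and induction, every $P_k$ is admissible. Hence so is the limit $P=L/(1-t)$. Since $L+tP=P$, one more application of (ii) proves the theorem. ∎

**Theorem 5.2.** *Let $X$ be $\mathbb Q$-factorial klt, and let $\mathfrak A$ be uniformly klt with $t<1$ and $B$ big. Let $H$ be ample with $K_{\mathfrak A}+H$ nef. Then there is a $K_{\mathfrak A}$-MMP with scaling of $H$, through $\mathbb Q$-factorial klt varieties, that ends with a good minimal model or a Mori fibre space.*

*Proof.* Replace $H$ by a general representative. Write $B\sim_{\mathbb R}c_1H+B_1$ with $c_1>0$ and $B_1\ge0$, and replace $B$ by $(1-s)B+s(c_1H+B_1)$ for small $s>0$. By (2.2), we may then assume that $B\ge cH$ for some $c>0$, and that $\mathfrak A_\lambda=(X,\mathcal F,B+\lambda H,t)$ is uniformly klt for $0\le\lambda\le1$. Put $L_\lambda=K_{\mathfrak A}+\lambda H$. We keep the same letters for birational transforms.

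Suppose we have reached a $\mathbb Q$-factorial klt model $X'$ and a number $\lambda>0$ such that, on $X'$, the divisor $L_\lambda$ is nef and $\mathfrak A_\lambda$ is uniformly klt. Initially $X'=X$ and $\lambda=1$. Theorem 5.1 gives a klt pair $(X',\Delta)$ with $\Delta\ge B/2$ and $L_\lambda\sim_{\mathbb R}(1-t)(K_{X'}+\Delta)$. Put
$$\lambda'=\max\Bigl\{0,\ \lambda-\frac{(1-t)c}4\Bigr\},\qquad\Delta'=\Delta-\frac{\lambda-\lambda'}{1-t}H\ \ge\ \frac B4.$$
Then $(X',\Delta')$ is klt with big boundary, and $L_{\lambda'}\sim_{\mathbb R}(1-t)(K_{X'}+\Delta')$. Run the $(K_{X'}+\Delta')$-MMP with scaling of $\Delta-\Delta'$. It terminates by [BCHM].

Each contracted ray is $L_{\lambda'}$-negative, and it is $L_\mu$-trivial for the current nef threshold $\mu>\lambda'$. So it is $H$-positive and $L_0$-negative. These are therefore steps of the $K_{\mathfrak A}$-MMP with scaling of $H$. By the negativity lemma, the log discrepancies of $\mathfrak A_{\lambda'}$ do not decrease, so $\mathfrak A_{\lambda'}$ stays uniformly klt.

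We reach either a Mori fibre space or the same situation with $\lambda'$ in place of $\lambda$. The step size $(1-t)c/4$ is fixed. So after finitely many rounds we reach a Mori fibre space or $\lambda=0$. In the second case, $L_0$ is semiample by Theorem 5.1 and [BCHM, Cor. 3.9.2]. ∎

**Lemma 5.3.** *Let $\mathfrak A$ be lc on a potentially klt variety $X$. Let $A$ be ample and $\varepsilon\in(0,1)$.*

1. *There is a uniformly klt structure $\mathfrak A'=(X,\mathcal F,B',t')$ with $t'<1$ and $K_{\mathfrak A'}\sim_{\mathbb R}K_{\mathfrak A}+A$, such that $B'\ge A'$ for some $0\le A'\sim_{\mathbb R}(1-\varepsilon)A$.*
2. *If $L=K_{\mathfrak A}+A$ is nef, there are $m>0$ and a klt pair $(X,\Delta)$ with $mL\sim_{\mathbb R}K_X+\Delta+(1-\varepsilon)A$.*

*Proof.* (1) Let $(X,\Delta_0)$ be klt. For small $\delta>0$, consider the structure $(X,\mathcal F,(1-\delta)B+\delta\Delta_0,(1-\delta)t)$. Its log discrepancies are $(1-\delta)a_{\mathfrak A}+\delta a_{X,\Delta_0}$, so it is uniformly klt. Subtracting its canonical divisor from $K_{\mathfrak A}+A$ leaves the sum of the two ample divisors
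$$(1-\varepsilon)A\qquad\text{and}\qquad\varepsilon A+\delta(K_{\mathfrak A}-K_X-\Delta_0).$$
Add general representatives of both to the boundary.

(2) Pull $\mathfrak A'$ back to a small $\mathbb Q$-factorialization, apply Theorem 5.1, and push forward. We obtain a klt pair $(X,\Delta_1)$ with $K_X+\Delta_1\sim_{\mathbb R}L/(1-t')$ and $\Delta_1\ge(1-\varepsilon)A'$. Put $\Delta=\Delta_1-(1-\varepsilon)A'$. This proves (2) with $(1-\varepsilon)^2$ in place of $1-\varepsilon$, which suffices since $\varepsilon$ is arbitrary. ∎

## 6. Proof of Theorem A

Part (1) follows from Lemma 5.3(2) and the klt base-point-free theorem. Part (5) is Lemma 5.3(2) with $A=-K$ and $L=0$.

The first statement of (4) follows from Lemma 5.3(1) and Theorem 5.2. For the second, take $A=sH$ with $s>0$ so small that $K+sH$ is not pseudo-effective, and scale by $(1-s)H$. The contracted rays are $H$-positive, hence $K$-negative.

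For (2) and (3), first let $R$ be a $K$-negative *exposed* ray. This means that $R=L^\perp\cap\overline{NE}(X)$ for a nef $\mathbb R$-divisor $L$. After multiplying $L$ by a large number, $A=L-K$ is ample by Kleiman's criterion. For every $\varepsilon\in(0,1)$, Lemma 5.3(2) gives a klt pair with
$$K_X+\Delta\sim_{\mathbb R}(1-\varepsilon)K+(m-1+\varepsilon)L.$$
So $R$ is a $(K_X+\Delta)$-negative extremal ray. It has a contraction $X\to Z$, and $L\sim_{\mathbb R,Z}0$. Hence $K_X+\Delta\sim_{\mathbb R,Z}(1-\varepsilon)K$.

If the contraction is birational, the canonical model $X^+$ of $(X,\Delta)$ over $Z$ exists by [BCHM]. It is the ample model of $K$ over $Z$, and it is potentially klt. The induced structure is lc by the negativity lemma. Taking $\varepsilon=1/2$ proves (3) for $R$.

Let $C$ be a rational curve of minimal degree in $R$. The length bound for $K_X+\Delta$ gives $-(1-\varepsilon)K\cdot C\le2n$ for every $\varepsilon$. So $-K\cdot C\le2n$.

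If $A_0$ is ample and $(K+A_0)\cdot R<0$, then $A_0\cdot C<2n$. Hence there are only finitely many such exposed rays. By Straszewicz's theorem, applied to a compact slice of $\overline{NE}(X)$, every extremal ray is a limit of exposed rays. So every $K$-negative extremal ray is exposed. Finally, $\overline{NE}(X)$ is the convex hull of its extremal rays. This proves (2) and (3). ∎

## 7. Proof of Theorem B

Fix $0<e<1/2$ with $a_{\mathfrak A}(E)\ge2e$ for all $E$. To apply Theorem 5.2, we must control the singularities of $X$ and show that $\mathfrak A$ is uniformly klt.

*Step 1: $X$ has a small $\mathbb Q$-factorial klt modification.* Let $W\to X$ be a log resolution with reduced exceptional divisor $\Sigma$. By [BCHM], the pair $(W,(1-e)\Sigma)$ has a $\mathbb Q$-factorial good minimal model $\pi:Y\to X$ over $X$. For a sufficiently ample divisor $A$ on $X$, the divisor
$$P=K_Y+(1-e)\Sigma_Y+\pi^*A$$
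is nef. Taking a general representative of $A$, it is the log canonical divisor of a klt pair.

Consider $D=(1-t)P+t(P+N_Y)+\pi^{-1}_*B$. By Theorem D and (2.3), it is pseudo-effective, and $\sigma_E(D)\le t\,\iota(E)$ for every $\pi$-exceptional prime divisor $E$. On the other hand,
$$D=\pi^*(K_{\mathfrak A}+A)+\sum_{E\subset\Sigma_Y}\bigl(a_{\mathfrak A}(E)-e+t\,\iota(E)\bigr)E.$$
By (2.1), we get $\sigma_E(D)>t\,\iota(E)$ for each such $E$. So there are none, and $\pi$ is small.

*Step 2: $\mathfrak A$ is uniformly klt.* In this step we replace $X$ by $Y$, so that $X$ is $\mathbb Q$-factorial klt. Choose an ample $A$ such that $P=(K_{\mathfrak A}+A)/(1-t)$ and $P-K_X$ are ample. Then
$$P=K_X+B+t(P+N)+A.$$
Fix a prime divisor $E_0$ over $X$. Choose $\eta\in(0,1/2)$ so small that $\eta\,a_X(E_0)\le1$ and $A_\eta=A+\eta(B+t(P+N))$ is ample.

We claim that for every klt pair $(X,\Delta)$ with $K_X+\Delta\sim_{\mathbb R}P$, there is an $e$-lc pair $(X,\Delta')$ with $K_X+\Delta'\sim_{\mathbb R}P$ and
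$$a_{X,\Delta'}(E_0)\le a_{\mathfrak A}(E_0)+2+t\,a_{X,\Delta}(E_0).\tag{7.1}$$

Let $\rho:V\to X$ be a log resolution of $(X,\Delta)$ on which $E_0$ is a divisor. Write $K_V+\Delta_V=\rho^*P+G$ up to $\mathbb R$-linear equivalence, where $\Delta_V$ and $G$ are the positive and negative parts of the crepant pullback of $\Delta$. Put $Z=\rho^*N-N_V-G$, which is $\rho$-exceptional. Theorem D for $(V,\Delta_V)$ and $N_V$ shows that $\rho^*(P+N)-Z$ is pseudo-effective and that
$$\sigma_E(\rho^*(P+N)-Z)\le\ell_E-\operatorname{ord}_EZ\quad\text{for all }E.\tag{7.2}$$
Since $\operatorname{ord}_{E_0}G=\max\{0,a_{X,\Delta}(E_0)-1\}$, formula (2.3) gives
$$\operatorname{ord}_{E_0}Z\ge\ell_{E_0}-1-a_{X,\Delta}(E_0).\tag{7.3}$$
Put
$$\Theta=(1-\eta)(\rho^*B+tZ)-K_{V/X},\qquad D=(1-\eta)t\,(\rho^*(P+N)-Z)+\rho^*A_\eta.$$
Then $D$ is big and $K_V+\Theta+D=\rho^*P$. By (7.2) and (2.4),
$$a_{V,\Theta}(E)-\sigma_E(D)\ge(1-\eta)a_{\mathfrak A}(E)+\eta\,a_X(E)\ge e+\eta\,a_X(E).$$
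By (2.2), Lemma 2.1 applies and gives a divisor $D'$. Put $\Delta'=\rho_*(\Theta+D')\ge0$. Then $K_X+\Delta'\sim_{\mathbb R}P$, and its pullback is $K_V+\Theta+D'$. So $(X,\Delta')$ is $e$-lc. Finally, $a_{X,\Delta'}(E_0)\le a_{V,\Theta}(E_0)$, and (7.3) gives (7.1). This proves the claim.

Start with a general representative of $P-K_X$ and iterate the claim. Since $t<1$, we obtain an $e$-lc pair $(X,\Delta)$ with $\Delta\sim_{\mathbb R}P-K_X$ and
$$a_{X,\Delta}(E_0)\le\frac{a_{\mathfrak A}(E_0)+3}{1-t}.$$
By Birkar's theorem quoted in Section 2, the pair $(X,(1+\kappa)\Delta)$ is lc for some $\kappa>0$ independent of $E_0$. Hence
$$\frac{\kappa}{1+\kappa}\,a_X(E_0)\le a_{X,\Delta}(E_0)\le\frac{1+3/(2e)}{1-t}\,a_{\mathfrak A}(E_0).$$
So $\mathfrak A$ is uniformly klt.

*Step 3: conclusion.* Return to the original $X$ and the small morphism $\pi:Y\to X$. Choose an ample $A$ with $K_{\mathfrak A}+A$ nef. On $Y$, add a general representative of $\pi^*A$ to the boundary and apply Theorem 5.1. The resulting klt pair has log canonical divisor $\sim_{\mathbb R,X}0$, so its pushforward to $X$ is klt. Thus $X$ is potentially klt.

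If $B$ is big and $K_{\mathfrak A}$ is pseudo-effective, Theorem 5.2 gives a good minimal model starting from $Y$. It is also a good minimal model of $\mathfrak A$, because $\pi$ is small.

If $K_{\mathfrak A}$ is big, write $\pi^*K_{\mathfrak A}\sim_{\mathbb R}\Gamma\ge0$ and add $s\Gamma$ to the boundary, for small $s>0$. By (2.2), the new structure is uniformly klt. It has big boundary, and its canonical divisor is $\sim_{\mathbb R}(1+s)\pi^*K_{\mathfrak A}$. So the previous case applies.

The canonical model is the image of the contraction defined by the semiample divisor on the good minimal model. Finite generation also follows from semiampleness. ∎

## 8. Proof of Theorem C

We follow Step 2 of the proof of the main theorem of [Has18], with boundedness of Fano varieties in place of the ACC theorems.

Put $e=(1-t_0)e_0$, and choose positive numbers $t_1<t_2<\cdots$ converging to $t_0$. The structure $(X,\mathcal F,0,t_k)$ has log discrepancies at least $(1-t_k)a_X\ge e$. After rescaling $H$, we may assume that $K_t+H$ is nef for all $t\in[0,1]$.

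By Theorem A(4), a $K_{t_k}$-MMP with scaling of $H$ ends with a Mori fibre space $X_k\to Z_k$. The variety $X_k$ is $\mathbb Q$-factorial klt, and $K_{t_k}+\tau(t_k)H$ is numerically trivial over $Z_k$. The log discrepancies of the structure do not decrease along the MMP. So $X_k$ is $e$-lc, by (2.4) and (4.10).

On the contracted ray, $K_{t_k}$ is negative, and $K_{t_0}$ is non-negative because it is pseudo-effective. Hence $N_{X_k}$ is positive and $K_{X_k}$ is negative on this ray. The general fibre is therefore an $e$-lc Fano variety. By [Bir21, Thm. 1.1], it contains a complete intersection curve $C_k$, lying in the smooth locus of $X_k$, with $0<-K_{X_k}\cdot C_k\le c(n,e)$.

Both $-K_{X_k}\cdot C_k$ and $N_{X_k}\cdot C_k$ are positive integers, and
$$t_k<r_k:=\frac{-K_{X_k}\cdot C_k}{N_{X_k}\cdot C_k}\le t_0.$$
The numerators are bounded and $r_k>t_1$, so the $r_k$ take finitely many values. Since they converge to $t_0$, we have $r_k=t_0$ for large $k$. This proves (1) and (2).

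Fix such a $k$. Every convex combination of $K_{t_k}+\tau(t_k)H$ and $K_{t_0}$ is pseudo-effective on $X$, and its transform is numerically trivial over $Z_k$. Subtracting any positive multiple of $H$ makes it negative on the curves in the fibres, hence not pseudo-effective. So $\tau$ is affine on $[t_k,t_0]$. ∎
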